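\documentclass{amsart}
\usepackage{amssymb, amsmath, fullpage}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tX}{\widetilde{\cX}}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}

\numberwithin{equation}{section}
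\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Periodic GKM Stacks, Theta Divisors, and Siegel Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A regular periodic triangulation of $\bR^m$ defines a formal Calabi-Yau GKM stack of dimension $m+1$, the total space of a Mumford degeneration. Its mirror is an ample divisor $\Theta$ in an abelian variety $A$ of dimension $m$.
\begin{enumerate}
\item[(i)] We prove mirror symmetry in all genera, for every $m\geq 2$, every polarization and every such triangulation. The formal equivariant orbifold Gromov-Witten classes converge, and are finite sums over graphs whose vertices lie in a fiber of the Gauss map of $\Theta$.
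\item[(ii)] We prove that the potentials are quasi-modular on the moduli of pairs $(A,\Theta)$ and satisfy holomorphic anomaly equations.
\item[(iii)] For the banana fourfold the anomaly vanishes. Its potentials of genus $g\geq 2$ are meromorphic vector-valued Siegel modular forms of degree three.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Formal GKM stacks}
Liu and Sheshmani \cite{LS} attach a formal smooth stack to an abstract stacky GKM graph, and define its equivariant Gromov-Witten (GW) invariants by localization. The examples which motivate this generality are periodic. They are the toric graphs of six-dimensional gauge theory \cite{HIV}, the banana configuration \cite{Br}, and the local Calabi-Yau manifolds of Kanazawa and Lau \cite{KL}, which exist in every dimension. The localization formula computes each invariant of these spaces. It does not say whether the generating functions converge, or which functions they are.

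\subsubsection{The banana threefold}
In dimension three one can use the topological vertex. Bryan computed the Donaldson-Thomas partition function of the fiber classes of the banana manifold. He and Pietromonaco deduced, through the GW/DT correspondence, that the genus $g\geq 2$ potential is a meromorphic Siegel modular form of degree two and weight $2g-2$ \cite{Br}; see also \cite{BT}. The modular group is that of the mirror, a curve of genus two.

\subsubsection{Higher dimensions}
In general the mirror is a hypersurface in an abelian variety, a variety of general type \cite{AAK, KL}. This duality has been studied through holomorphic disks \cite{KL} and through homological mirror symmetry \cite{ACLL, HMS}. To our knowledge, no higher genus mirror theorem has appeared for it in dimension greater than three. There the vertices of the localization formula are integrals of four or more Hodge classes, and the topological vertex does not apply. For smooth families of abelian varieties, Siegel quasi-modularity of GW classes has been conjectured by Oberdieck \cite{Ob}. The invariants studied here are supported on a totally degenerate fiber.

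\subsubsection{Toric mirror symmetry}
For honest GKM targets, Givental's formula \cite{Gi, Zo} expresses all genera in terms of genus zero. For toric stacks the genus zero theory is given by the mirror theorem of Coates, Corti, Iritani and Tseng \cite{CCIT1, CCIT2}. These are the inputs to the proof of the remodeling conjecture \cite{FLZ2}. We use them too, with the resummation of localization graphs in the form given by Coates, Givental and Tseng \cite{CGT}. The idea that quasi-modularity reflects a choice of splitting goes back to \cite{BCOV, ABK}, and our formulation is close to that of Coates and Iritani \cite{CI}.

The periodic case has a new feature. The K\"ahler class has no equivariant lift, so the period matrix of the mirror is not a coordinate on equivariant quantum cohomology. We therefore do not use a differential equation in the K\"ahler parameters. Instead we compare two filtrations: that of theta functions by their order, and that of periodic cohomology classes by their degree. The comparison determines Givental's $R$-matrix and also bounds its failure to be modular.

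\subsection{Summary of results}
Let $m\geq 2$, and let $\Lambda\subset N=\bZ^m$ be a sublattice of finite index $d$. A regular $\Lambda$-periodic lattice triangulation of $\bR^m$ defines a formal smooth GKM stack $\cX$ with an action of $T=(\bC^*)^m$ (Section \ref{sec:periodic}). Write $\la\in\bC^m$ for the equivariant parameter.

\subsubsection{Mirror symmetry in all genera}
The mirror of $\cX$ is the divisor
$$
\Theta=\Big\{\sum_{v\in N}a_v\,e^{\pi i\, v\cdot\tau v+v\cdot x}=0\Big\}\subset A=\bC^m/2\pi i(\bZ^m+\tau\Lambda),
$$
where $\tau$ is in the Siegel upper half space and $a_v$ is $\Lambda$-periodic. For general parameters the form $\la\cdot dx$ has $m!\,d$ zeros on $\Theta$. Theorem \ref{thm:mirror} expresses the GW classes of $\cX$ in $H^*(\Mbar_{g,n})$ through two kinds of data: stationary phase expansions at these zeros, and periods of $A\setminus\Theta$. The classes converge near the large radius limit and continue meromorphically in the mirror parameters.

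\subsubsection{Quasi-modularity}
By Theorem \ref{thm:quasi}, the genus $g\geq2$ potential $F_g$ is a polynomial in finitely many functions which do not depend on $g$. Its coefficients are meromorphic modular forms of weight $2g-2$ on the moduli of triples $(A,\Theta,\la)$, and it satisfies holomorphic anomaly equations. All triangulations with the same polarization type have equivalent GW theories after analytic continuation (Corollary \ref{cor:crepant}).

\subsubsection{Siegel modular forms}
The banana manifold of dimension $m+1$ is the basic example with $\Lambda=N$ (Example \ref{ex:banana}). Its K\"ahler parameter is $\tau$ itself. Theorem \ref{thm:siegel} states the following.
\begin{enumerate}
\item[(i)] For every $m$ and every $g\geq 2$, the restriction of the GW class to $\cM_g$ is a meromorphic vector-valued Siegel modular form of degree $m$.
\item[(ii)] For $m=2,3$ and $g\geq2$, the potential $F_g(\tau,\la)$ is a homogeneous polynomial of degree $(m-2)(g-1)$ in $\la$, is meromorphic in $\tau$, and satisfies
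\begin{equation}\label{eqn:law}
F_g\big(\ga\tau,(C\tau+D)\la\big)=\det(C\tau+D)^{2g-2}F_g(\tau,\la),\qquad
\ga=\begin{pmatrix}*&*\\ C&D\end{pmatrix}\in \mathrm{Sp}(2m,\bZ).
\end{equation}
\end{enumerate}
For $m=2$, part (ii) recovers the modularity found in \cite{Br}. For $m=3$ it gives forms of degree three, and $F_3\neq0$ (Example \ref{ex:F3}). For $m\geq4$ we prove only quasi-modularity of $F_g$. We do not determine the polar divisors of these forms.

\section{Periodic toric Calabi-Yau stacks}\label{sec:periodic}

\subsection{Periodic triangulations}
Let $\cT$ be a $\Lambda$-invariant triangulation of $N_\bR$ with vertex set $V\subset N$. Let $\cK$ be the space of functions on $N_\bR$ which are affine on each simplex, and whose restriction to $V$ is a quadratic form plus a $\Lambda$-periodic function.

\begin{definition}
The triangulation is {\em regular} if $\cK$ contains a convex function $\nu$ whose domains of linearity are the maximal simplices.
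\end{definition}

We assume this and fix $\nu$. Its quadratic part is positive definite.

Let $\hat N=N\oplus\bZ$ and $\hat v=(v,1)$. The {\em height} of $b=(u,k)$ is $|b|=k$. An element $\ell\in\Lambda$ acts on $\hat N$ by $\ell b=(u+k\ell,k)$. The cones over the simplices of $\cT$ form a $\Lambda$-invariant fan. This fan defines a smooth toric Calabi-Yau stack $\tX$, locally of finite type, whose toric divisors $D_v$, $v\in V$, are proper. We extend functions in $\cK$ linearly over each cone.

\subsection{The stacky GKM graph}
The torus $T=N\otimes\bC^*$ acts on $\tX$ and commutes with $\Lambda$. A maximal simplex $\si$ with vertices $v_0,\ldots,v_m$ gives a chart $[\bC^{m+1}/G_\si]$, where $G_\si=\hat N/\sum\bZ\hat v_i$. Its tangent weights $w_i$ are determined by
$$
(\la,0)=\sum_{i=0}^m w_i\hat v_i .
$$
The only linear relation among them is $\sum w_i=0$, so they are pairwise independent. No two facets of a simplex are parallel, so $\si$ does not share a facet with one of its translates. The quotient of the GKM graph of $\tX$ by $\Lambda$ is therefore a finite abstract stacky GKM graph. Let $\cX$ be the associated formal smooth GKM stack \cite{LS}. It is the completion of Mumford's degeneration \cite{Mu} along its 1-skeleton.

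\begin{example}[banana manifolds]\label{ex:banana}
Let $\Lambda=N=\bZ^{m+1}/\bZ(1,\ldots,1)$, and cut $N_\bR$ by the hyperplanes $u_a-u_b\in\bZ$. All $G_\si$ are trivial. The $m!$ fixed points of $\cX$ correspond to the cyclic orders of $\{0,\ldots,m\}$. The weights at a fixed point are the differences $\la_a-\la_b$ of consecutive entries. For $m=2$ the graph has two vertices joined by three edges.
\end{example}

\subsection{Curve classes}
A curve class $\beta$ defines a linear function $\langle\vp,\beta\rangle=\sum_v(D_v\cdot\beta)\vp(v)$ on $\cK$. It is unchanged by translation of the curve. We weight curves by
$$
Q^\beta=e^{\langle\vp,\beta\rangle},\qquad \vp\in\cK\otimes\bC,
$$
and write the quadratic part of $\vp$ as $\pi i\,v\cdot\tau v$. In Example \ref{ex:banana}, if $\pi i\,v\cdot\tau v=\frac12\sum_{a<b}t_{ab}(v_a-v_b)^2$, the edges crossing $u_a-u_b\in\bZ$ have weight $e^{t_{ab}}$.

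We also use $\Lambda$-periodic variables $y_u$ for $u\in N\setminus V$, and we put $y_v=1$ for $v\in V$. Let $\cO$ be the complete local ring of series in the $y_u$ and $Q^\beta$ with complex coefficients. Here $\beta$ runs over the points of a sufficiently fine lattice in the cone spanned by the edges. The {\em order} of $Q^\beta y^n$ is $\langle\nu,\beta\rangle+\sum n_u$. The {\em large radius limit} is $Q=y=0$.

\subsection{Equivariant Chen-Ruan cohomology}
Let $H$ be the state space of the graph over $\bC(\la)$, with its Poincar\'e pairing and its unit $\one$. It has a basis $\one_{\si,c}$, where $\si$ runs over the maximal simplices modulo $\Lambda$, and $c=\sum c_i\hat v_i\in\hat N$ has $0\leq c_i<1$. Its dimension is $\sum_\si|G_\si|=m!\,d$. We write $\phi_a,\phi^a$ for dual bases, and $\eta=\sum\phi_a\otimes\phi^a$.

An element $b\in\hat N$ of positive height is uniquely $\sum b_v\hat v$, with $b_v\geq0$ supported on a simplex. Put $\{b\}=\sum\{b_v\}\hat v$, where braces denote fractional parts. Define
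$$
e_b=\prod_v D_v^{\lfloor b_v\rfloor}\one_{\{b\}},\qquad [b]=\sum_{\ell\in\Lambda}e_{\ell b}\in H .
$$

\begin{definition}
Let $H_k$ be the $\bC(\la)$-span of the classes $[b]$ with $1\leq|b|\leq k$. Let $\EE_k\subset H[z]$ be the $\bC$-span of the $z^j[b]$ with $j\geq0$, $|b|\geq1$ and $j+|b|\leq k$.
\end{definition}

If $b=c+\sum_{c_i=0}\hat v_i$, then $|b|\leq m+1$ and $[b]=(\prod_{c_i=0}w_i)\one_{\si,c}$. Hence
\begin{equation}\label{eqn:filtration}
0=H_0\subset H_1\subset\cdots\subset H_{m+1}=H .
\end{equation}

\section{Formal Gromov-Witten classes}\label{sec:GW}

Let $t\in H$ have coefficients in the maximal ideal of $\cO$. For $2g-2+n>0$ define
$$
\Omega^t_{g,n}(\ga_1,\ldots,\ga_n)=\sum_{\beta,k}\frac{Q^\beta}{k!}\,
\mathrm{st}_*\left(\frac{\prod_{i\leq n}\mathrm{ev}_i^*\ga_i\prod_{i>n}\mathrm{ev}_i^*t}{e_T(N^{\mathrm{vir}})}\cap[\Mbar_{g,n+k}(\cX,\beta)^T]^w\right),
$$
where $\mathrm{st}$ is the map to $\Mbar_{g,n}$ and $[\ ]^w$ is the weighted virtual class of \cite{LS}. For $g\geq2$ put $F_g=\int_{\Mbar_g}\Omega^t_{g,0}$.

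\subsection{Genus zero}\label{sec:truncation}
In genus zero the localization graphs are trees, so they lift to $\tX$. We compare $\tX$ with toric stacks of finite type as follows.

Let $\Pi$ be the convex hull of a large finite subset of $V$. The heights $\nu(v)$, $v\in V\cap\Pi$, define a subdivision of $\Pi$. Refine it to a regular triangulation. This contains every simplex of $\cT$ lying in $\Pi$, and it defines a semi-projective toric stack $\cX_\Pi$ on which $\nu$ is nef. The weights of $T$ at its fixed points are pairwise independent, so its localization formula specializes from the big torus to $T$.

The orders of the edges of $\tX$ have a positive lower bound. Hence the graphs of bounded order which meet a given fixed point are the same for $\tX$ and $\cX_\Pi$, once $\Pi$ is large. The usual genus zero identities therefore hold for $\cX$. In particular, with double brackets denoting genus zero descendant series at $t$, the operator
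$$
S_t(z)^{-1}\ga=\ga+\sum_a\Big\langle\!\!\Big\langle\ga,\frac{\phi_a}{-z-\psi}\Big\rangle\!\!\Big\rangle\phi^a
$$
satisfies $S_t(-z)^*S_t(z)=1$ and
\begin{equation}\label{eqn:two-point}
\frac{\eta}{z+z'}-\sum_{a,b}\Big\langle\!\!\Big\langle\frac{\phi_a}{-z-\psi},\frac{\phi_b}{-z'-\psi}\Big\rangle\!\!\Big\rangle\phi^a\otimes\phi^b
=\frac{\big(S_t(z)^{-1}\otimes S_t(z')^{-1}\big)\eta}{z+z'} .
\end{equation}
To each order, $S_t$ is a rational function of $z$ of the form $1+O(1/z)$.

\subsection{Sums over stable graphs}\label{sec:graph-sum}
We recall Givental's construction, in the form of \cite[Section 2]{PPZ}. Let $\Cr$ be a set with $\dim H$ elements. Give $\bC^{\Cr}$ the standard bilinear form, with Casimir element $\eta_0$. Let $K(z):H\to\bC^{\Cr}[[z]]$ satisfy $(K(-z)\ga,K(z)\ga')=(\ga,\ga')$, and assume that the coordinates of $\mathsf v=K(0)\one$ are invertible. Put $\mathsf T(z)=z(\mathsf v-K(z)\one)$.

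The class $\Omega[K]_{g,n}(\ga_1,\ldots,\ga_n)$ is a sum over stable graphs $\Gamma$ with vertices labeled by $\Cr$. Each graph contributes $1/|\mathrm{Aut}\,\Gamma|$ times the pushforward, under the gluing map, of the product of
\begin{itemize}
\item $K(\psi)\ga_i$ for the $i$-th leg;
\item $\big(\eta_0-(K(\psi)\otimes K(\psi'))\eta\big)/(\psi+\psi')$ for each edge;
\item $\sum_k\frac1{k!}\mathsf v_p^{2-2h-l-k}\,\pi_*\big(\mathsf T_p(\psi_{l+1})\cdots\mathsf T_p(\psi_{l+k})\big)$ for a vertex of genus $h$, valence $l$ and label $p$.
\end{itemize}
Here $\pi$ forgets the last $k$ points, and on each half-edge one takes the component given by the label of its vertex. The result is a cohomological field theory with unit $\one$.

\begin{example}[fixed points]\label{ex:Tseng}
Let $\Cr$ be the set of pairs $p=(\si,\chi)$, with $\si$ a fixed point of $\cX$ and $\chi$ a character of $G_\si$. Define $\Delta(z)\one_{\si,c}$ to have the component
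\begin{equation}\label{eqn:Delta}
\frac{\chi(c)}{|G_\si|}\prod_{i=0}^m w_i^{c_i-\frac12}\exp\Big(\sum_{j\geq1}\frac{(-1)^{j+1}B_{j+1}(c_i)}{j(j+1)}\frac{z^j}{w_i^j}\Big)
\end{equation}
at $(\si,\chi)$, and no components over other fixed points. Here $B_j$ is the Bernoulli polynomial. Let $\Omega^{0,u}$ and $S^0_u$ be the classes and the operator of $\bigsqcup_\si[\bC^{m+1}/G_\si]$ at a point $u$. Givental's formula for these stacks \cite{Ts, FLZ1, Te, Zo} states that, for a diagonal matrix $U$ vanishing at $u=0$, the series $e^{U/z}\Delta\,(S^0_u)^{-1}$ has no negative powers of $z$, and
$$
\Omega^{0,u}=\Omega\big[e^{U/z}\Delta\,(S^0_u)^{-1}\big].
$$
\end{example}

\subsection{Resummation of the localization formula}\label{sec:resum}
We need the argument of \cite{Gi, CGT} for the formal stack $\cX$, in two settings.
\begin{enumerate}
\item[(a)] $Z$ is the set of fixed points. Rational functions of $z$ are expanded at $z=0$.
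\item[(b)] All $G_\si$ are trivial, $\varpi$ is a nonzero linear form in $\la$, and $Z$ is the union of the fixed points and the edges with weight proportional to $\varpi$. These edges are disjoint. We complete $\bC(\la)$ at $\varpi$. We expand $1/(w-z)$ in powers of $w/z$ if $w$ is proportional to $\varpi$, and in powers of $z/w$ otherwise.
\end{enumerate}
Let $\Omega^{Z,u}$ and $S^Z_u$ refer to the total space of the normal bundle of $Z$. Write $[\ ]_+$ for the part of an expansion with nonnegative powers.

\begin{proposition}\label{prop:resum}
There is a unique $u$, of positive order, such that $[zS^Z_uS_t^{-1}\one]_+$ vanishes at $z=0$. For this $u$, the series $K^Z=S^Z_uS_t^{-1}$ has no negative powers of $z$. Moreover $\Omega^t$ is the sum over stable graphs with $\Omega^{Z,u}$ at the vertices and with the insertions
$$
K^Z(\psi)\ga_i,\qquad \frac{\eta-(K^Z(\psi)\otimes K^Z(\psi'))\eta}{\psi+\psi'},\qquad \psi\big(\one-K^Z(\psi)\one\big)
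$$
at the legs, at the edges, and at any number of forgotten markings, respectively.
\end{proposition}

\begin{proof}
The equation for $u$ has the form $u=t+(\text{terms of higher order or independent of }u)$, so it has a unique solution. Write $S=S^Z_u$.

Cut a localization graph along the edges which do not map to $Z$. By the localization formula of \cite{LS}, its contribution factors over the pieces and the cut edges. Summing over the internal structure of a piece gives a descendant class of the theory of $Z$. In this class an adjacent cut edge appears as an insertion $a/(w-\psi)$, with $a\in H$ and $w$ its tangent weight. Unstable pieces follow the usual conventions.

In the graph of pieces, remove the genus zero trees which carry none of the $n$ markings, and then shrink the chains of bivalent genus zero pieces. A stable graph remains. Thus $\Omega^t$ is a sum over stable graphs, with the descendant theory of $Z$ at each vertex and with three kinds of insertions:
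\begin{itemize}
\item $\ep(\psi)$, the sum of $t$ and of all removed trees, at any number of forgotten markings;
\item $L(\psi)\ga_i$, the sum of $\ga_i$ and of all chains ending in the $i$-th marking;
\item $E(\psi,\psi')$, the sum of all chains with two free ends.
\end{itemize}
Apply the comparison of descendant and ancestor classes \cite[Appendix 2]{CG} at each vertex. The vertex becomes $\Omega^{Z,u}$, and the insertions become $z\one+[S(\ep-z\one)]_+$, $[SL]_+\ga_i$ and $[(S\otimes S)E]_+$.

These are identified in genus zero. Sort the graphs contributing to $S_t^{-1}$ by the piece which carries the insertion $\phi_a/(-z-\psi)$. This shows that $-zS_t^{-1}\one$ is the point of Givental's cone of $Z$ with nonnegative part $\ep-z\one$. It also shows that $S_t^{-1}\ga$ is the tangent vector at this point with nonnegative part $L\ga$. By the choice of $u$, the tangent space consists of the vectors $S^{-1}a$ with $a=[a]_+$. Hence $K^Z=[K^Z]_+$, and
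$$
[SL]_+=K^Z,\qquad [S(\ep-z\one)]_+=-zK^Z\one .
$$
Finally, sort the graphs on the left of \eqref{eqn:two-point} according to whether the two markings lie on the same piece. The left side becomes
$$
(S^{-1}\otimes S^{-1})\Big(\frac{\eta}{z+z'}-[(S\otimes S)E]_+\Big).
$$
Applying $S\otimes S$ to \eqref{eqn:two-point} gives the edge term.
\end{proof}

\begin{corollary}\label{cor:Givental}
There is a diagonal matrix $U$ of positive order such that $K=e^{U/z}\Delta S_t^{-1}$ has no negative powers of $z$, and $\Omega^t=\Omega[K]$.
\end{corollary}

\begin{proof}
Substitute Example \ref{ex:Tseng} into case (a). The leg operators compose and the edge terms telescope. The insertions at forgotten markings add up to $z(\mathsf v'-K\one)$ for a constant vector $\mathsf v'$. The dilaton equation replaces $\mathsf v'$ by $K(0)\one$.
\end{proof}

\section{Theta functions and mirror symmetry}\label{sec:mirror}

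\subsection{The mirror}\label{sec:LG}
For $b=(u,k)\in\hat N$ and $(x,x_0)\in\bC^m\times\bC$ put $\bx^b=\exp(\vp(b)+u\cdot x+kx_0)$. Define
$$
\theta_b=\sum_{\ell\in\Lambda}\bx^{\ell b}\quad(|b|\geq1),\qquad W=\sum_{v\in N}y_v\bx^{\hat v}=e^{x_0}\theta(x).
$$
These series converge for $\mathrm{Im}\,\tau>0$. They are invariant under $2\pi i\bZ^{m+1}$ and under
$$
(x,x_0)\mapsto(x+2\pi i\tau\ell,\ x_0+\ell\cdot x+\pi i\,\ell\cdot\tau\ell),\qquad\ell\in\Lambda .
$$
Let $\Theta\subset A$ be the divisor of $\theta$. The quotient $Y$ of $\bC^{m+1}$ by these transformations is the complement of the zero section in $\cO_A(-\Theta)$. The $\theta_b$ of height $k$, with $b$ taken modulo $\Lambda$, are the standard basis of $R_k=H^0(A,\cO_A(k\Theta))$. Put
$$
\RR_k=\bigoplus_{j\geq0,\ l\geq1,\ j+l\leq k}z^jR_l .
$$

The general $\Theta$ is smooth, since the family contains the \'etale pullbacks of principal theta divisors and the general one of these is smooth \cite{AM}. Consider the multivalued function $W-\la\cdot x$ on $Y$. Its critical points are given by $\theta=0$ and $e^{x_0}d\theta=\la\cdot dx$. They form the fiber over $[\la]$ of the Gauss map, which for smooth $\Theta$ is finite of degree $\Theta^m=m!\,d$.

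For a simplex $\si$ use the coordinates $X_i=\bx^{\hat v_i}$. At the large radius limit the function becomes, up to a constant,
\begin{equation}\label{eqn:limit}
\sum_{i=0}^m(X_i-w_i\log X_i).
\end{equation}
It has $|G_\si|$ nondegenerate critical points, lying over $X_i=w_i$. They persist near the limit. Those of different simplices modulo $\Lambda$ are distinct in $Y$, because different monomials of $W$ dominate there. So they are all the critical points, and we label them by the set $\Cr$ of Example \ref{ex:Tseng}.

\subsection{Hypergeometric series}
For rational $s$, define the rational function
$$
\langle w\rangle_s=z^{s-\{s\}}\frac{\Gamma(s+w/z)}{\Gamma(\{s\}+w/z)} .
$$
Let $b=0$ or $|b|\geq1$. Define $I(\bx^b)$ by its restrictions to the fixed points of $\tX$:
\begin{equation}\label{eqn:I-local}
I(\bx^b)|_\si=\sum_{n}Q^\beta\prod_v\frac{y_v^{n_v}}{n_v!\,(-z)^{n_v}}\prod_{i=0}^m\langle w_i\rangle_{s_i}\,\one_{\si,\sum\{s_i\}\hat v_i}.
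\end{equation}
Here $n$ runs over the finitely supported functions $N\setminus\{v_0,\ldots,v_m\}\to\bZ_{\geq0}$, and $s_i$ and $\beta$ are determined by
$$
\bx^b\prod_v(\bx^{\hat v})^{n_v}=Q^\beta\prod_iX_i^{s_i}.
$$
The class $\beta$ is nonnegative on convex functions, so it lies in the cone spanned by the edges. Since $\nu$ grows quadratically, only finitely many terms have bounded order, even after summing over the translates of $b$. We obtain $H$-valued series $I(1)$ and $I(\theta_b)$, and we extend $I$ linearly over $\cO[z]$.

Since $\langle0\rangle_{-n}=1/(n!\,(-z)^n)$, formula \eqref{eqn:I-local} is the restriction of
\begin{equation}\label{eqn:I-global}
I(\bx^b)=\sum_{n,s}Q^\beta\prod_{u\notin V}\frac{y_u^{n_u}}{n_u!\,(-z)^{n_u}}\prod_{v\in V}\langle D_v\rangle_{s_v}\,\one_{\sum\{s_v\}\hat v}.
\end{equation}
In this sum $\sum s_v\hat v=b+\sum n_u\hat u$, and the vertices with $s_v\notin\bZ_{\leq0}$ lie in one simplex.

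\begin{lemma}\label{lem:infinity}
Let $|b|=k\geq1$. In the expansion of $I(\theta_b)$ at $z=\infty$, the coefficient of $z^j$ vanishes for $j\geq k$. For $j<k$ it is an $\cO$-linear combination of classes $[b']$ of height $k-j$. Also $I(1)=\one-t/z+O(z^{-2})$, where $t$ has positive order and is a combination of classes of height one.
\end{lemma}

\begin{proof}
Each term of \eqref{eqn:I-global} is homogeneous of degree $k$, where $z$ and $D_v$ have degree one and a twisted sector has its age as degree. Since $\sum s_v=k+\sum n_u>0$, some $s_v$ is positive. If it is an integer, the term is divisible by $D_v$. If not, the term lies in a twisted sector. Hence every nonzero monomial in the expansion is $z^je_{b'}$ with $|b'|=k-j\geq1$. Now sum over $\Lambda$. For $b=0$ the same argument applies to every term except $n=s=0$.
\end{proof}

From now on $t$ is this class, the {\em mirror map}. It involves only divisors and twisted sectors of age one.

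\begin{lemma}\label{lem:CCIT}
We have $I(1)=S_t^{-1}\one$. To each order, $S_tI(\theta_b)$ is a polynomial in $z$.
\end{lemma}

\begin{proof}
Consider first $\cX_\Pi$, with the sums in \eqref{eqn:I-global} restricted to the points of $\Pi$. The mirror theorem \cite[Theorem 31]{CCIT1} applies to a semi-projective toric stack, extended by any finite set of lattice points in the support of its fan. It states that the extended $I$-function, evaluated at $-z$, lies on Givental's cone.

Extend by the points $\hat u$ with $u\in(N\setminus V)\cap\Pi$, and by $b$. When the variable of $b$ is zero, this point of the cone is $-zI(1)=-z\one+t+O(1/z)$. It therefore equals $-zS_t^{-1}\one$. The derivative in the variable of $b$ is $I(\bx^b)$. This is a tangent vector, so $S_tI(\bx^b)$ is polynomial in $z$ to each order.

To a given order, the restrictions of these two statements to a given fixed point involve only simplices and lattice points in a bounded region. By Section \ref{sec:truncation} they hold on $\tX$. Finally sum over the translates of $b$.
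\end{proof}

The next proposition is the comparison of filtrations.

\begin{proposition}\label{prop:lattice}
For each $b$ with $|b|\geq1$ there is $f_b\in\RR_{|b|}\otimes\cO$ such that
\begin{equation}\label{eqn:normalized}
I(f_b)=[b]+O(1/z).
\end{equation}
Any such element satisfies $I(f_b)=S_t^{-1}[b]$. For every $k$, the map $S_tI$ sends $\RR_k\otimes\cO$ onto $\EE_k\otimes\cO$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:infinity}, the polynomial part of $I$ at $z=\infty$ is a map $\RR_k\otimes\cO\to\EE_k\otimes\cO$ of free modules of finite rank. At the large radius limit it sends $z^j\theta_b$ to $z^j[b]$ plus terms involving classes of smaller height. It is surjective there, hence surjective by Nakayama's lemma. This gives $f_b$. The polynomial $S_tI(f_b)$ equals $[b]+O(1/z)$, so it equals $[b]$. Thus the image of $S_tI$ contains $\EE_k\otimes\cO$.

Conversely, let $f\in\RR_k\otimes\cO$. The leading term of the polynomial part of $I(f)$ is a combination of terms $z^j[b]$ with $j+|b|\leq k$. Subtract the same combination of the elements $z^jf_b\in\RR_k\otimes\cO$, and repeat. We reach an element $f'$ with $I(f')=O(1/z)$. Then the polynomial $S_tI(f')$ vanishes, so $S_tI(f)\in\EE_k\otimes\cO$.
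\end{proof}

\subsection{Periods}
Condition \eqref{eqn:normalized} is a normalization of periods. The hyperplane $\sum_{i=0}^m\xi_i=1$ contains a compact $m$-cycle, the generalized Pochhammer cycle, on which each $\log\xi_i$ has a continuous branch. On this cycle \cite[Section 6]{Be}
\begin{equation}\label{eqn:Poch}
\int\prod_i\xi_i^{\alpha_i-1}\,d\xi_1\cdots d\xi_m=\frac{\prod_iG(\alpha_i)}{\Gamma(\sum_i\alpha_i)},\qquad G(\alpha)=(1-e^{-2\pi i\alpha})\Gamma(\alpha).
\end{equation}
Put $\xi_i=X_i/\sum_jX_j$. The cycle lifts to the universal cover $\bC^m$ of $A$. Its lifts modulo $2\pi i\bZ^m$ are indexed by the characters of $G_\si$. Choose one lift $\Gamma_p$ for each $p=(\si,\chi)$. Near the large radius limit $|W-\sum X_i|<|\sum X_i|$ on $\Gamma_p$, so the cycle avoids $\theta=0$.

\begin{lemma}\label{lem:periods}
Let $f\in R_k$ with $k\geq1$, and write $I(f)=\sum I_{\si,c}(f)\one_{\si,c}$. With suitable orientations,
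$$
\int_{\Gamma_p}\frac{f}{W^k}\prod_i\xi_i^{w_i/z}\,dx=\frac{1}{|G_\si|\,(k-1)!\,z^k}\sum_c\chi(c)\,I_{\si,c}(f)\prod_iz^{c_i}G\Big(c_i+\frac{w_i}z\Big).
$$
The coefficients of $I(f)$ at $z=\infty$ converge near the large radius limit. They continue holomorphically along every path of parameters $(\vp,y)$ on which $\Theta$ is smooth.
\end{lemma}

\begin{proof}
Expand $W^{-k}$ in powers of $W-\sum X_i$. The expansion converges uniformly on $\Gamma_p$. The term indexed by $n$ has the coefficient $(-1)^{|n|}(k+|n|-1)!/((k-1)!\prod n_v!)$, where $|n|=\sum n_v$. Integrate it by \eqref{eqn:Poch} with $\alpha_i=s_i+w_i/z$. Since $\sum\alpha_i=k+|n|$, the factor $(k+|n|-1)!$ cancels, and comparison with \eqref{eqn:I-local} gives the formula.

The function $G$ is entire and $G(c_i)\neq0$. So we can solve for the $I_{\si,c}(f)$ near $z=\infty$. On $\Gamma_p$ the factor $\prod\xi_i^{w_i/z}$ is $e^{\la\cdot(x-x_p)/z}$, where $x_p$ is affine in $\vp$. Hence the coefficients of $I(f)$ are linear combinations of the periods $\int_{\Gamma_p}x^\alpha fW^{-k}dx$, with coefficients polynomial in $\la$ and $\vp$. Along a path of smooth divisors the pair $(A,\Theta)$ moves by an isotopy. The isotopy lifts to $\bC^m$ and transports the cycles.
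\end{proof}

We choose the $f_b$ by Cramer's rule, using a minor which is invertible at the large radius limit. Their coefficients then converge and continue meromorphically. So does $t$, because $\one$ is a $\bC(\la)$-linear combination of classes $[b]$.

\subsection{Stationary phase}
Let $h_p$ be the Hessian determinant of $F=W-\la\cdot x$ at $p\in\Cr$, in the coordinates $(x,x_0)$. For a function $f$ on $Y$, let
$$
\Phi_p(f)=h_p^{-1/2}\big(f(p)+O(z)\big)
$$
be the formal stationary phase expansion at $p$ of $(2\pi z)^{-(m+1)/2}\int e^{-(F-F(p))/z}f\,dx\,dx_0$.

\begin{lemma}\label{lem:phase}
There is a diagonal matrix $U'$ of positive order such that $\Phi(f)=e^{U'/z}\Delta I(f)$ for $f=1$ and for all $f\in\RR_k$. Here $I(f)$ is expanded at $z=0$.
\end{lemma}

\begin{proof}
The computation is that of the toric case \cite{CCIT2}. Let $p^0$ be the critical point of \eqref{eqn:limit} to which $p$ tends, and let $U'_p$ be the difference of the critical values at $p$ and $p^0$. A formal Gaussian integral is unchanged when its center is moved by an amount of positive order. So we may compute at $p^0$, after expanding $f\exp(-(W-\sum X_i)/z)$ in monomials $X^s$.

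Integration by parts replaces $X^s$ by $\prod_i\langle w_i\rangle_{s_i}X_i^{\{s_i\}}$. This produces \eqref{eqn:I-local}. The integral of $X^c$ is $\chi(c)|G_\si|^{-1}$ times the asymptotic expansion of $\prod_iz^{c_i+w_i/z}\Gamma(c_i+w_i/z)$. By Stirling's formula, its normalization is \eqref{eqn:Delta}.
\end{proof}

\subsection{The mirror theorem}

\begin{theorem}\label{thm:mirror}
Let $\cX$ be defined by a regular periodic triangulation of $\bR^m$, $m\geq2$, and let $t$ be the mirror map. There is a unique linear map $K$ with $K[b]=\Phi(f_b)$ for all $b$. It satisfies $K\one=\Phi(1)$, and
$$
\Omega^t_{g,n}=\Omega[K]_{g,n}\qquad\text{whenever }2g-2+n>0 .
$$
For $\la$ in a compact set on which no tangent weight vanishes, all these classes converge on a common neighborhood of the large radius limit. They continue meromorphically along every path of parameters $(\vp,y)$ on which $\Theta$ is smooth.
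\end{theorem}

\begin{proof}
Let $K=e^{U/z}\Delta S_t^{-1}$ be as in Corollary \ref{cor:Givental}. Lemmas \ref{lem:CCIT} and \ref{lem:phase} give $K\one=e^{(U-U')/z}\Phi(1)$. Both $K\one$ and $\Phi(1)$ are power series in $z$, and the components of $\Phi(1)$ are invertible. Hence $U=U'$, and
\begin{equation}\label{eqn:K-Phi}
\Phi(f)=K\big(S_tI(f)\big)\qquad\text{for }f\in\RR_k\otimes\cO .
\end{equation}
Proposition \ref{prop:lattice} gives $K[b]=\Phi(f_b)$. By \eqref{eqn:filtration}, finitely many of these equations determine $K$.

The coefficients of $\Phi_p(f_b)$ are polynomials in $h_p^{-1/2}$ and in the derivatives of $F$ and $f_b$ at $p$. Each class $\Omega[K]_{g,n}$ involves finitely many of them. It is symmetric in the critical points and independent of the square roots. The last two assertions now follow from Lemma \ref{lem:periods}.
\end{proof}

\subsection{Polynomiality}

\begin{proposition}\label{prop:poly}
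Suppose that all $G_\si$ are trivial, and that each $\ga_i$ is $\one$ or a class $[b]$. Then every coefficient of $\Omega^t_{g,n}(\ga_1,\ldots,\ga_n)$ is a polynomial in $\la$.
\end{proposition}

\begin{proof}
The denominators in the localization formula are products of linear forms. Fix one such form $\varpi$, and use case (b) of Section \ref{sec:resum}. Let $\fo$ be the completed local ring of $\bC[\la]$ at $\varpi$, and put $H_\fo=H_T^*(Z)\otimes\fo$. The variety $Z$ is proper and its normal weights are units of $\fo$. So the theory of $Z$, including $\eta$, is defined over $\fo$ on the lattice $H_\fo$.

On a component of $Z$, each $D_v$ is either invertible in $H_\fo$ or topologically nilpotent. The denominators in \eqref{eqn:I-global} are of the form $D_v+cz$ with $c\neq0$. Hence the expansion of $I(\theta_b)$ has coefficients in $H_\fo$.

The classes $[b]$ include the classes of the fixed points and of the edges. After division by the invertible normal Euler class, these generate the cohomology of each component of $Z$. So the $[b]$ generate $H_\fo$. We have $S_t^{-1}[b]=I(f_b)$, and $f_b$ does not depend on $\la$. Therefore the coefficients of $S_t^{-1}$ preserve $H_\fo$. It follows that $u$ and $K^Z$ in Proposition \ref{prop:resum} are defined over $\fo$, and $\Omega^t_{g,n}(\ga_1,\ldots,\ga_n)$ has no pole along $\varpi=0$.
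\end{proof}

\section{Modularity}\label{sec:modular}

\subsection{Modular forms}
Consider triples consisting of a torsor $A$ under an abelian variety, an ample divisor $\Theta$ of the polarization type given by $N/\Lambda$, and a holomorphic 1-form. They form an irreducible algebraic stack, which our parameters $(\vp,y,\la)$ dominate. Let $\bK$ be its function field.

The general triple has no automorphisms. Indeed, an automorphism of $(A,\Theta)$ which fixes a general 1-form is a translation. The translations preserving the linear system $|\Theta|$ form a finite group acting faithfully on it. So the generic triple is defined over $\bK$.

Choose a volume form $\omega$ on the generic $A$ which is defined over $\bK$, and write $\omega=\mu\,dx$. A {\em meromorphic modular form of weight $l$} is an element of $\mu^l\bK$. Let $\bF\supset\bK$ be the field of meromorphic functions on a small connected open set of parameters near the large radius limit.

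\subsection{Frames}
Let $\cA$ be the algebra of functions on the critical scheme. It is an \'etale $\bK$-algebra. Over $\bF$ we identify it with $\bF^{\Cr}$ by $a\mapsto(h_p^{-1/2}a(p))_p$. The pairing becomes $\sum_pa(p)a'(p)/h_p$, which is $\mu^{-2}$ times a pairing defined over $\bK$.

The variety $Y$, the function $W$, the spaces $R_k$ and the closed form $dF$ are algebraic, and stationary phase expansions do not depend on coordinates. Therefore $\Phi(1)\in\cA[[z]]$ and the maps $\Phi:\RR_k\to\cA[[z]]$ are defined over $\bK$. Let $\cA_k$ be the image of $R_1\oplus\cdots\oplus R_k$ in $\cA$, with $\cA_k=0$ for $k\leq0$.

\begin{definition}
A {\em frame} over an extension of $\bK$ is a series $B(z)\in\mathrm{End}(\cA)[[z]]$ such that
$$
B(0)=1,\qquad B(-z)^*B(z)=1,\qquad B1=\Phi(1),\qquad
B\Big(\bigoplus_{j\geq0}z^j\cA_{k-j}\Big)=\Phi(\RR_k)\quad(1\leq k\leq m+1).
$$
\end{definition}

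By \eqref{eqn:K-Phi} and Proposition \ref{prop:lattice}, $K$ maps $\bigoplus_jz^jH_{k-j}$ onto $\Phi(\RR_k)$ over $\bF$. In particular $K(0)$ is an isometry which sends $\one$ to $1$ and $H_k$ onto $\cA_k$. We use it to identify $H$ with $\cA$ over $\bF$. Then $\cA_{m+1}=\cA$, and $K$ is a frame, the {\em GW frame}.

Let $\cU$ be the group of series $P=1+\sum_{j\geq1}P_jz^j$ such that
$$
P(-z)^*P(z)=1,\qquad P1=1,\qquad P_j\cA_k\subset\cA_{k-j}.
$$
These are polynomials of degree at most $m$. So $\cU$ is a unipotent algebraic group over $\bK$.

\begin{lemma}\label{lem:torsor}
The frames form a torsor under $\cU$, and there is a frame $B_0$ defined over $\bK$.
\end{lemma}

\begin{proof}
If $B$ is a frame, then $BP$ is a frame exactly when $P\in\cU$. Since $K$ is a frame, the two spaces in the last condition of the definition have the same dimension. That condition is therefore equivalent to the inclusions $B\cA_k\subset\Phi(\RR_k)$. Hence the frames are the points of a closed $\bK$-subscheme of the affine space $\mathrm{Hom}(\cA,\Phi(\RR_{m+1}))$. It has a point over $\bF$, so it has a point over the algebraic closure of $\bK$. The first Galois cohomology of a unipotent group vanishes in characteristic zero, so it has a point over $\bK$.
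\end{proof}

\subsection{Holomorphic anomaly equations}
For a frame $B$, write $\langle\cdots\rangle_g$ for the integrals of $\Omega[B]$ against $\psi$ classes, and put $F_g(B)=\langle\ \rangle_g$. For $r$ in the Lie algebra of $\cU$, let $\partial_r$ be the derivative along $B\mapsto Be^{sr}$. Define $\rho^{ab}_{jk}$ by
$$
-\frac{\big(r(z)\otimes1+1\otimes r(z')\big)\eta}{z+z'}=\sum\rho^{ab}_{jk}\,\phi_az^j\otimes\phi_bz'^k .
$$

\begin{theorem}\label{thm:quasi}
There is $P\in\cU(\bF)$ such that $\Omega^t=\Omega[B_0P]$. For $g\geq2$, the potential $F_g$ is a polynomial in the coordinates of $P$ whose coefficients are meromorphic modular forms of weight $2g-2$. This polynomial satisfies
\begin{equation}\label{eqn:HAE}
\partial_rF_g=\frac12\sum\rho^{ab}_{jk}\Big(\langle\phi_a\psi^j,\phi_b\psi^k\rangle_{g-1}+\sum_{h=1}^{g-1}\langle\phi_a\psi^j\rangle_h\langle\phi_b\psi^k\rangle_{g-h}\Big).
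\end{equation}
\end{theorem}

\begin{proof}
Take $P=B_0^{-1}K$. If we use $\omega$ in place of $dx$, the graph sum for $B_0P$ is a contraction of tensors on $\cA$ which are polynomial in $P$ and defined over $\bK$. Returning to $dx$ multiplies the pairing by $\mu^{-2}$, and the genus $g$ graph sum by $\mu^{2g-2}$.

The vertex terms depend only on $B1=\Phi(1)$, so they do not vary. The derivative of the edge term is $\sum\rho^{ab}_{jk}\,\psi^jB(\psi)\phi_a\otimes\psi'^kB(\psi')\phi_b$. Cutting the differentiated edge gives \eqref{eqn:HAE}.
\end{proof}

\begin{corollary}\label{cor:crepant}
Let $\cX$ and $\cX'$ be defined by regular periodic triangulations of $\bR^m$ with $N/\Lambda\cong N/\Lambda'$. After analytic continuation and a rescaling of the pairing, their GW classes in all genera are related by the Givental action of one element of $\cU$.
\end{corollary}

\begin{proof}
The two mirrors have the same polarization type, so their parameters dominate the same moduli stack. The analytic continuation of a frame is a frame. Now apply Theorem \ref{thm:mirror} and Lemma \ref{lem:torsor}.
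\end{proof}

\subsection{Banana manifolds}
Let $\cX$ be as in Example \ref{ex:banana}. The only class of height one is $\sum_vD_v$, which restricts to $\sum w_i=0$ at each fixed point. Hence
$$
H_1=0,\qquad t=0,
$$
and $\theta$ is Riemann's theta function. By Proposition \ref{prop:poly}, the quantities $(\one,\one)=\Omega_{0,3}(\one,\one,\one)$ and $\int\Omega_{1,1}(\one)$ are polynomial in $\la$. They are homogeneous of degrees $-m-1$ and $-1$, so
\begin{equation}\label{eqn:vanish}
(\one,\one)=0,\qquad\int_{\Mbar_{1,1}}\Omega_{1,1}(\one)=0 .
\end{equation}

\begin{lemma}\label{lem:Hm}
We have $H_m=\one^\perp$. If $m=3$, the image of $H_2$ in $\one^\perp/\langle\one\rangle$ lies in a non-isotropic line.
\end{lemma}

\begin{proof}
The pairing $([b],\one)$ is the integral of the compactly supported class $e_b$ over $\tX$. It vanishes for $|b|\leq m$ by degree. Conversely, let $b$ be the sum of the $m$ vertices of the wall between $\si$ and $\si'$. Then $[b]=(\delta_\si-\delta_{\si'})/w$, where $\delta_\si$ is the class of the fixed point and $w$ is the weight of the edge. The graph is connected, so these classes span $\one^\perp$.

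Let $m=3$. The symmetry $-1$ of $\cT$ reverses cyclic orders and changes the signs of all weights. It permutes the six fixed points freely. There are four weights at each point, so the permutation is a $\bC(\la)$-linear isometry of $H$. Its invariant subspace $H^+$ is nondegenerate of dimension three, and contains the isotropic vector $\one$. Hence $(H^+\cap\one^\perp)/\langle\one\rangle$ is a non-isotropic line.

A point of height two is $b=\hat v+\hat v'$, where $v$ and $v'$ are equal or adjacent. It is fixed by the symmetry $u\mapsto v+v'-u$. The restrictions of $[b]$ are quadratic in the weights, so $[b]\in H^+$.
\end{proof}

\begin{lemma}\label{lem:Lie}
Let $m=2$ or $3$. Every element of the Lie algebra of $\cU$ has the form
$$
r(z)\ga=z\big((\ga,\one)D+(\ga,D)\one\big)\qquad\text{with }(D,\one)=0 .
$$
\end{lemma}

\begin{proof}
Write $r=\sum r_jz^j$. Then $r_j$ is symmetric for odd $j$ and skew for even $j$. Since $H_1=0$, we have $r_j=0$ for $j\geq m$, and $r_{m-1}$ kills the hyperplane $H_m=\one^\perp$.

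For $m=3$, the skew map $r_2$ thus has rank at most one, so it vanishes. The map $r_1$ sends $H_3$ to $H_2$, and kills $H_2$ and $\one$. It induces a symmetric endomorphism of $\one^\perp/\langle\one\rangle$ with square zero. By Lemma \ref{lem:Hm} its image lies in a non-isotropic line. Such an endomorphism is zero.

In both cases $r=r_1z$, and the symmetric form $(r_1\ga,\ga')$ vanishes on $\one^\perp$. This gives the formula for $r$. The condition $r_1\one=0$ gives $(D,\one)=0$.
\end{proof}

\begin{proposition}\label{prop:no-anomaly}
Let $m=2$ or $3$, and $g\geq2$. Then $F_g(B)$ does not depend on the frame $B$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:Lie}, equation \eqref{eqn:HAE} reads
$$
\partial_rF_g=-\langle\one,D\rangle_{g-1}-\sum_{h=1}^{g-1}\langle\one\rangle_h\langle D\rangle_{g-h}.
$$
By the unit axiom, the integrands of $\langle\one,D\rangle_{g-1}$ and of $\langle\one\rangle_h$ for $h\geq2$ are pulled back from spaces of smaller dimension. These integrals vanish.

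It remains to treat $\langle\one\rangle_1$. Since $r\one=0$, differentiating its graph sum gives $\partial_r\langle\one\rangle_1=-\langle\one,\one,D\rangle_0=-(\one,D)=0$. The group $\cU$ is connected, so $\langle\one\rangle_1$ is the same for all frames. It vanishes for the GW frame by \eqref{eqn:vanish}. Hence $\partial_rF_g=0$ at every frame.
\end{proof}

A {\em meromorphic Siegel modular form of degree $m$ and type $(k,l)$} is a homogeneous polynomial of degree $k$ in $\la$, with coefficients meromorphic in $\tau$, which satisfies \eqref{eqn:law} with $l$ in place of $2g-2$. Equivalently, it is a meromorphic section of $\mathrm{Sym}^k\mathbb E^\vee\otimes(\det\mathbb E)^l$, where $\mathbb E$ is the Hodge bundle on the moduli of principally polarized abelian varieties.

\begin{theorem}\label{thm:siegel}
Let $\cX$ be the banana manifold of dimension $m+1\geq3$, and let $g\geq2$.
\begin{enumerate}
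\item[(i)] Write $\Phi_p(1)=h_p^{-1/2}\exp(-\sum_{j\geq1}a_j(p)z^j)$. Then
$$
\Omega_{g,0}|_{\cM_g}=\sum_{p\in\Cr}h_p^{g-1}\exp\Big(\sum_{j\geq1}a_j(p)\kappa_j\Big).
$$
Its component in $H^{2j}(\cM_g)$ is a meromorphic Siegel modular form of degree $m$ and type $((m+1)(g-1)-j,\ 2g-2)$.
\item[(ii)] If $m=2$ or $3$, then $F_g$ is a meromorphic Siegel modular form of degree $m$ and type $((m-2)(g-1),\ 2g-2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only the graphs without edges contribute over $\cM_g$. The standard expression of the vertex term by $\kappa$ classes gives the formula in (i), which does not involve the frame. In (ii), independence of the frame is Proposition \ref{prop:no-anomaly}. In both cases we may use $B_0$, so the series are expansions of elements of $\mu^{2g-2}\bK$. In particular they are meromorphic in $(\tau,\la)$.

For $\ga\in\mathrm{Sp}(2m,\bZ)$, the map $x\mapsto{}^t(C\tau+D)^{-1}x$, followed by a translation, identifies the triple at $(\tau,\la)$ with the triple at $(\ga\tau,(C\tau+D)\la)$. Elements of $\bK$ are therefore invariant, and $\mu$ is multiplied by $\det(C\tau+D)$. This proves the transformation law. The series are polynomial in $\la$ by Proposition \ref{prop:poly}, and their degrees are given by the virtual dimension.
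\end{proof}

\begin{example}\label{ex:F3}
Let $m=3$. Taking $\ga=-1$ shows that $F_g=0$ for even $g$. We check that $F_3\neq0$. Write $\mathsf c_j$ for the Chern classes of the Hodge bundle on $\Mbar_3$. By Mumford's relations, a fixed point contributes
$$
\int_{\Mbar_3}\prod_{i=0}^3\frac{w_i^3-\mathsf c_1w_i^2+\mathsf c_2w_i-\mathsf c_3}{w_i}
=\frac{\prod_{i<j}(w_i+w_j)}{w_0w_1w_2w_3}\int_{\Mbar_3}\mathsf c_1\mathsf c_2\mathsf c_3
$$
to the constant term, and the last integral is $1/1451520$. The sum of the fractions over the six cyclic orders is a symmetric quadratic form in the differences $\la_a-\la_b$. Its value at $(0,1,2,3)$ is $40$. Hence
$$
F_3=\frac1{725760}\sum_{a<b}(\la_a-\la_b)^2+O(Q).
$$
\end{example}

\end{document}
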